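# Ramanujan graphs can be grown one vertex at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adding a vertex to a $d$-regular graph while keeping it regular changes at least $3d/2$ edges. We show that this minimum is compatible with optimal spectral expansion. For every even $d\ge4$ there is an infinite sequence of simple non-bipartite $d$-regular Ramanujan graphs, each obtained from the previous one by adding a vertex and changing exactly $3d/2$ edges. A randomized polynomial-time algorithm generates it. A deterministic polynomial-time algorithm achieves the same cost with eigenvalue bound $2\sqrt{d-1}+\varepsilon$.

## 1. Introduction

Fix $d=2r\ge4$. The degree must be even if graphs of all large orders are to exist. Put $q=d-1$ and $\rho=2\sqrt q$. Let $\lambda(G)$ be the largest absolute value of an adjacency eigenvalue of $G$ on $\mathbf 1^\perp$. The graph is *Ramanujan* if $\lambda(G)\le\rho$. The Alon–Boppana bound says that $\lambda(G)\ge\rho-o(1)$.

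Dinitz, Schapira and Valadarsky [DSV] introduced *expanding expanders*. These are sequences of $d$-regular expanders in which each graph arises from the previous one by adding a vertex and changing few edges. The number of changed edges is the *expansion cost*, and it is at least $3d/2$. This value is attained by an **insertion**: delete a matching of $r$ edges and join a new vertex to its $d$ endpoints. They left open how good the expansion and the cost can be simultaneously.

**Previous results.**

- [DSV] gave explicit multigraphs with cost $5d/2$ and edge expansion $d/3-O(\sqrt{d\log^3d})$. Infinitely many of their graphs have $\lambda\ge d/2-o(1)$.
- Cohen and Cohen [CC] used weighted partial lifts to give an explicit sequence with cost $O(d)$ and $\lambda\le\sqrt d\,\mathrm{polylog}\,d$. They also proved, non-explicitly, that there are sequences within a small additive term of the Ramanujan bound.

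For a single size, Huang, McKenzie and Yau [HMY] proved that about 69% of regular graphs are Ramanujan. Deterministic constructions with $\lambda\le\rho+\varepsilon$ appear in [MOP, Al]. These results do not relate consecutive sizes.

**New results.** We show that there is no trade-off between expansion and cost.

**Theorem 1.** For every even $d\ge4$ there is $a>0$ with the following property. For every large $N$, a randomized algorithm generates simple $d$-regular graphs $G_N,G_{N+1},\dots$, where $G_n$ has $n$ vertices and each graph arises from the previous one by an insertion. It reaches $G_n$ in expected time $\mathrm{poly}(n)$. With probability $1-O(N^{-1/5})$,
$$\lambda(G_n)\le2\sqrt{d-1}-n^{-2/3+a}\qquad\text{simultaneously for all }n\ge N.$$

**Theorem 2.** For every even $d\ge4$ and $\varepsilon>0$ there are $N$ and a sequence $(G_n)_{n\ge N}$ of simple $d$-regular graphs, each arising from the previous one by an insertion, with $\lambda(G_n)\le2\sqrt{d-1}+\varepsilon$. The graph $G_n$ is computable deterministically in time $\mathrm{poly}(n)$.

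The margin in Theorem 1 exceeds the scale $n^{-2/3}$ of the edge fluctuations of random regular graphs; see [CM] for related work on graphs below the Ramanujan bound. We do not obtain the exact Ramanujan bound deterministically.

**Method.** The construction for Theorem 1 plans ahead, loosely in the manner of FlipHash [ML], which solves the minimal-disruption problem for hashing. FlipHash solves the problem at anchor sizes, the powers of two. For any other size it draws from the *next* anchor, rejects indices that are not yet present, and falls back on the *previous* anchor. Minimal disruption then holds for every outcome of the randomness.

Our anchors are nested random regular graphs. An intermediate graph is a later anchor with some vertices rejected, and we analyse it from an earlier anchor. The new point is that we may choose which vertices to reject. We bias this choice so that the accepted vertices push the extreme eigenvalues inward.

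Growth by random insertions appears in [LS, SHPG]. Alon [Al] controls eigenvalues under modifications at far-apart places. Theorem 2 uses matrix pessimistic estimators, as in [WX].

Throughout, $c,C>0$ denote constants independent of $n$, and $n$ is large.

## 2. How insertions change the spectrum

Let $H$ be $d$-regular with adjacency matrix $A$. For a sign $s=\pm1$ and real $z$, put
$$Q_H(f)=z\|f\|^2-s\langle f,Af\rangle .$$
Suppose $G$ arises from $H$ by modifications with disjoint sets of *ports* $D_i\subset V(H)$. Modification $i$ adds some vertices and changes edges only among these vertices and $D_i$. Writing $t_i$ for the values on its new vertices,
$$Q_G(f,t)=Q_H(f)+\sum_i\Delta_i(f|_{D_i},t_i)$$
for quadratic forms $\Delta_i$.

Let $\mathcal V=\mathbf 1^\perp$ if $s=1$, and $\mathcal V=\mathbb R^{V(H)}$ if $s=-1$. By Courant–Fischer, **if $Q_G(f,t)\ge0$ for both signs, all $f\in\mathcal V$ and all $t$, then $\lambda(G)\le z$.**

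Choose a *top space* $\mathcal T\subset\mathbf 1^\perp$, spanned by eigenvectors, such that $z-sA$ is positive definite on $\mathcal V\ominus\mathcal T$. Let $R$ be its inverse there, extended by zero.

Fix $0<\theta\le q^{-1/2}$, and put $g=\theta/(1-\theta^2)$ and $\alpha=g(1-s\theta)^2>0$. Let $K_\theta$ be the direct sum of $r$ copies of $g\left(\begin{smallmatrix}1&s\theta\\ s\theta&1\end{smallmatrix}\right)$, one for each edge of a matching. For an edge $e=xy$ define
$$\hat\psi(e)=\psi(x)+\psi(y),\qquad u_\psi(e)=\psi(x)^2+\psi(y)^2,\qquad \tau_\psi(e)=2s\psi(x)\psi(y)-\theta u_\psi(e).$$
For a tuple $\mathbf e=(e_1,\dots,e_r)$ define
$$T_{\mathbf e}(\psi)=\sum_i\tau_\psi(e_i)-\alpha\Big(\sum_i\hat\psi(e_i)\Big)^2,\qquad U_{\mathbf e}(\psi)=\sum_iu_\psi(e_i).$$

**Lemma 3.** Let $D=\bigcup D_i$, and suppose $R|_D\preceq K=\bigoplus K_i$ with every $K_i\succ0$. For $\psi\in\mathcal T$ and $h\in\mathcal V\ominus\mathcal T$,
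$$Q_G(\psi+h,t)\ge Q_H(\psi)+\sum_i\inf_{w,t_i}\big[w^\top K_i^{-1}w+\Delta_i(\psi|_{D_i}+w,t_i)\big].\tag{1}$$
Suppose modification $i$ is one insertion at $\mathbf e$, that $K_i=K_\theta+\sigma I$, and that $|z-\theta^{-1}-q\theta|\le\sigma$, with $\sigma$ sufficiently small. Then its infimum is at least $T_{\mathbf e}(\psi)-C_0\sigma U_{\mathbf e}(\psi)$, where $C_0=C_0(d,\theta)$.

*Proof.* For every $y$ we have $Q_H(h)\ge2\langle y,h\rangle-\langle y,Ry\rangle$. Taking $y=K^{-1}h|_D$ gives $Q_H(h)\ge h|_D^\top K^{-1}h|_D$. Since $Q_H(\psi+h)=Q_H(\psi)+Q_H(h)$, this proves (1).

For the second claim, first take $\sigma=0$. Write $x=\psi|_{D_i}$, and let $\bar p$ be the port matched to $p$. The blocks of $K_\theta^{-1}$ are $\left(\begin{smallmatrix}1/\theta&-s\\-s&1/\theta\end{smallmatrix}\right)$, and
$$\Delta(x,t)=zt^2-2st\sum_p x_p+s\sum_p x_px_{\bar p}.$$
The bracket in (1) therefore equals
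$$\|w\|^2/\theta+2s\sum_pw_p(x_{\bar p}-t)+\Delta(x,t).$$
Minimizing over $w$ and using $z-d\theta=1/g$ leaves
$$t^2/g+2(\theta-s)t\sum_p x_p-\theta\|x\|^2+s\sum_p x_px_{\bar p}.$$
Its minimum over $t$ is $T_{\mathbf e}(\psi)$. The computation also shows that the form is positive definite in $(w,t)$. So the minimum is a quadratic form in $x$ whose coefficients depend smoothly on $(\sigma,z)$ near this point. ∎

Summing over all edges gives
$$\sum_{e\in E(H)}\big(\tau_\psi(e)-\alpha\hat\psi(e)^2\big)=\frac{1+\theta^2}{1+s\theta}\,\langle\psi,(sA-\rho_\theta)\psi\rangle,\qquad\rho_\theta=\frac{2d\theta}{1+\theta^2}.\tag{2}$$
Here $\rho_\theta=\rho$ for $\theta=q^{-1/2}$, and $\rho_\theta<\rho$ for smaller $\theta$. If $\psi\perp\mathbf 1$, then $\sum_e\hat\psi(e)=0$. Hence, for $r$ independent uniform edges of an $n$-vertex graph, $\mathbb E\,T_{\mathbf e}(\psi)$ is $1/n$ times (2).

Let $A_\ell(x,y)$ count non-backtracking walks of length $\ell$ from $x$ to $y$.

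**Lemma 4.** Let $X$ be an infinite $d$-regular graph with at most one cycle in each component. Then $\|A\|\le\rho$ and $A_\ell(x,y)\le2$. For complex $\omega$ with $0<|\omega|<q^{-1/2}$,
$$(\omega^{-1}+q\omega-sA)^{-1}(x,y)=\frac{\omega}{1-\omega^2}\sum_{\ell\ge0}(s\omega)^\ell A_\ell(x,y).\tag{3}$$
Moreover, $\langle f,(\rho-sA)f\rangle\ge c\,f(x)^2$ for all $f\in\ell^2$ and all $x$, with $c=c(d)$.

*Proof.* Orient each component towards an end, or towards and around its cycle. Every vertex then has one parent and $q$ children. Summing $2|f(x)f(y)|\le\sqrt q f(x)^2+f(y)^2/\sqrt q$ over child–parent pairs $(x,y)$ gives $\|A\|\le\rho$.

A non-backtracking walk is determined by its ends, its length and its direction around the cycle. So $A_\ell(x,y)\le2$.

For small $\omega$, (3) is the standard generating function for non-backtracking walks. It extends by analyticity. Thus the diagonal of $(z-sA)^{-1}$ is bounded uniformly in $z>\rho$. Cauchy–Schwarz gives $f(x)^2\le C\langle f,(z-sA)f\rangle$. Let $z\downarrow\rho$. ∎

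## 3. The construction for Theorem 1

In Sections 3 and 4, $\theta=q^{-1/2}$. Let $\mathcal G_n$ be the set of simple $d$-regular graphs on $[n]$.

### 3.1 Cited facts about random regular graphs

There are $b\in(0,1/5]$ and an integer $L=\Theta(\log n)$, with $d^{2L}\le n^{1/20}$ and $\theta^L\le n^{-b}$, for which the following holds. Fix any small $a>0$ and put $\kappa=n^{-2/3+a}$. With probability $1-O(n^{-0.9})$, a uniform graph in $\mathcal G_n$ is **good**, meaning:

- **(G1)** Every ball of radius $4L$ contains at most one cycle, and at most $n^{1/10}$ of these balls contain a cycle.
- **(G2)** All nontrivial eigenvalues have $|\lambda|\le\rho+\kappa$. For each $x\ge\kappa$, at most $Cnx^{3/2}$ of them have $|\lambda|\ge\rho-x$.
- **(G3)** Every unit eigenvector $\varphi$ has $\|\varphi\|_\infty^2\le n^{-1+a}$.
- **(G4)** For both signs and all $x,y$, the entry $(\rho+\mathrm in^{-1/2}-sA)^{-1}(x,y)$ is within $O(n^{-b})$ of the same entry for the *tree extension* of the radius-$L$ neighbourhood of $\{x,y\}$. The tree extension attaches infinite trees to restore degree $d$.

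(G1) is the standard local structure of random regular graphs; see [HY, §2.1]. (G2) follows from optimal rigidity [HMY, Theorem 1.1]. (G3) is the eigenvector delocalization theorem of [HY]. (G4) is the local law of [HY], as restated in [HMY, §2.4].

Fix a rational $0<a\le\min(b/10,1/1000)$.

### 3.2 A nested sequence of nearly uniform graphs

**Lemma 5.** There is a Markov chain $(H_n)_{n\ge n_0}$, samplable in expected polynomial time, in which $H_v\in\mathcal G_v$ arises by inserting vertex $v$ into $H_{v-1}$ at an ordered matching $\mathbf e_v$. It satisfies:

1. Given the past, $\mathbf e_v$ is within total variation $O(1/v)$ of $r$ independent uniform edges of $H_{v-1}$.
2. There is an event $\mathcal E$ of probability $1-O(n_0^{-0.8})$ with $\Pr(\mathcal E,\,H_n=G)\le2/|\mathcal G_n|$ for all $n$ and $G$.

*Proof.* For $G'\in\mathcal G_{n+1}$, let $\nu(G')$ count the perfect matchings of the neighbourhood of $n+1$ that consist of non-edges. These correspond bijectively to the ways of obtaining $G'$ by inserting $n+1$ into a member of $\mathcal G_n$.

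Take $H_{n_0}$ uniform. From $G$, choose an insertion with result $G'$ with probability $1/(Z(G)\nu(G'))$, where $Z(G)$ normalizes. Order its matching at random.

Call two edges *close* if they meet or are joined by an edge. Give a tuple of $r$ edges weight $1/\nu(G')$ if it is a matching, and weight $0$ otherwise. All tuples without a close pair have weight $1/(d-1)!!$, and they form a $1-O(1/n)$ fraction. This proves the first claim.

Let $\gamma(G)$ count the cycles of length at most four. Tuples with two or more close pairs form an $O(n^{-2})$ fraction. If a tuple has only one close pair, and that pair is disjoint and joined by exactly one edge, then its weight depends only on $d$. The number of ordered pairs of this kind is $ndq^2+O(\gamma)$. The number of intersecting pairs depends only on $n$ and $d$. There are $O(\gamma)$ other close pairs. Hence
$$Z(G)=Z_n\big(1+O((1+\gamma(G))/n^2)\big),$$
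with $Z_n$ independent of $G$.

A fixed graph with $i$ vertices and $j$ edges has $O(n^{i-j})$ expected copies in a uniform regular graph [Wo]. So $\mathbb E\gamma^2=O(1)$. Also $\Pr(\nu=0)=O(n^{-2})$, because $\nu=0$ requires two edges inside the neighbourhood of a given vertex. Since $\sum_GZ(G)=|\{G':\nu(G')>0\}|$, we get
$$|\mathcal G_{n+1}|=Z_n|\mathcal G_n|(1+O(n^{-2})).$$

Let $p_n$ be the maximum over $G$ of the probability that $H_n=G$ and $\gamma(H_k)\le k^{0.9}$ for all $k<n$. Summing over the $\nu(G')$ predecessors of $G'$ gives $p_{n+1}\le p_n(1+O(n^{-1.1}))/Z_n$. Thus $p_n|\mathcal G_n|\le2$ when $n_0$ is large.

The first violation of $\gamma(H_n)\le n^{0.9}$ therefore occurs at time $n$ with probability $O(n^{-1.8})$. Let $\mathcal E$ be the event that there is no violation. ∎

### 3.3 Anchors and rejection

Put $n_0=\lfloor N/2\rfloor$ and $n_{j+1}=n_j+\lceil n_j^{1/3+5a}\rceil$. The *anchors* are $H^j=H_{n_j}$. The *blocks* are the integer intervals $B_j=(n_j,n_{j+1}]$.

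For $H\in\mathcal G_n$, define a matrix and a kernel on edges by
$$F_H=(A/\rho)^{2\lceil1/\kappa\rceil}(I-\mathbf 1\mathbf 1^\top/n),\qquad k_H(e,f)=\lfloor n^{1-3a}\rfloor\,\langle\mathbf 1_e,F_H\mathbf 1_f\rangle,$$
where $\mathbf 1_e$ indicates the endpoints of $e$. If some $|k_H(e,f)|$ exceeds $1$, replace $k_H$ by zero.

The kernel is rational and computable in polynomial time. It is positive semidefinite and has zero row sums. If $H$ is good, (G2) gives $\operatorname{tr}F_H=O(n\kappa^{3/2})=O(n^{3a/2})$. By (G3) the kernel is then $O(n^{-a/2})$, so it is not replaced.

For $i\ge1$, consider $v\in B_i$ with $\mathbf e_v=(e_1,\dots,e_r)$. If all these edges belong to $H^{i-1}$, declare $v$ **early** with probability
$$\tfrac12\big(1-k_{H^{i-1}}(e_1,e_2)\big),$$
using a fresh coin. All other vertices are rejected for now and wait for their turn. The coins do not affect the chain. Let $S_i$ be the set of early vertices in $B_i$, with $S_0=\emptyset$, and let $S=\bigcup S_i$.

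**The sequence.** Start from $H^0$ with $S_1$ inserted. In phase $j=0,1,\dots$, insert first $B_j\setminus S_j$ and then $S_{j+2}$, each in increasing order. Every vertex $v$ is inserted at its own matching $\mathbf e_v$. Output the graphs from order $N$ onward.

During phase $j$ the vertex set has the form
$$W=[p]\cup(S\cap(p,p']),\tag{4}$$
where either $n_j\le p\le n_{j+1}$ and $p'=n_{j+2}$, or $p=n_{j+1}$ and $n_{j+2}\le p'\le n_{j+3}$.

If $v\in S_i\cap(p,p']$, then $n_{i-1}\le p<v$. Its edges lie in both $H^{i-1}$ and $H_{v-1}$, so they lie in $H_p$. The chain uses each edge at most once. Hence every prescribed insertion is possible, and the graph on $W$ is $H_p$ with the early vertices of $(p,p']$ inserted. In particular, the cost is exactly $3d/2$ for every outcome of the randomness.

## 4. Proof of Theorem 1

Fix a phase $j$ and a sign $s$. Write $H=H^j$, $n=n_j$, $m=n_{j+1}-n_j$ and $J=(n,n_{j+3}]$, so that $|J|\le4m$. Condition on the history up to time $n$, and assume $H$ is good. We prove:

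**Claim.** Outside an event of conditional probability $O(n^{-2})$, if $H^{j+3}$ is good, then every graph $G$ of phase $j$ has $\lambda(G)\le\rho-\kappa$.

By Lemma 5, all anchors are good except with probability
$$O(n_0^{-0.8})+O\Big(\sum_jn_j^{-0.9}\Big)=O(n_0^{-1/5}).$$
So the Claim implies Theorem 1.

Put $z=\rho-\kappa$ and $\kappa_1=n^{-2/3+44a}$. For an eigenvalue $\lambda$ write $\mu=z-s\lambda$. Let $\mathcal T$ be spanned by the nontrivial eigenvectors with $\mu<\kappa_1$. By (G2) and (G3),
$$\dim\mathcal T\le Cn^{66a},\qquad\psi(x)^2\le Cn^{-1+67a}\|\psi\|^2\quad(\psi\in\mathcal T).\tag{5}$$

For $v\in J$, the graph $H_{v-1}$ differs in $O(m)$ edges from $H$, and also from $H^{i-1}$ when $v\in B_i$, $i\ge1$. Lemma 5 therefore gives:

(∗) Given the past, $\mathbf e_v$ is within total variation $O(m/n)$ of $r$ independent uniform edges of $H$. The same holds with $H^{i-1}$ in place of $H$.

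### Step 1. All but boundedly many insertions are isolated

An insertion subdivides $r$ edges and identifies the subdivision points. So every later edge is a piece of a unique edge of $H$, its *root*. The roots of $v\in J$ are the roots of the edges in $\mathbf e_v$. Distances below are measured in $H$.

Call $v$ *regular* if the radius-$4L$ balls at the endpoints of its roots are trees, and its roots are at distance more than $2L+2$ from each other and from all roots of earlier vertices of $J$. The edges of a regular vertex equal its roots.

By (∗) and (G1), the conditional probability that $v$ is irregular is $O(md^{2L}/n+n^{-0.9})\le n^{-0.6}$. The probability of eight or more irregular vertices is thus at most $(4mn^{-0.6})^8\le n^{-2}$. Exclude this event.

Call $v$ *isolated* if it is regular and its roots are at distance more than $L$ from the roots of all other vertices of $J$. A root of an irregular vertex is within distance $L$ of at most one root of a regular vertex. So at most $8(r+1)$ vertices are not isolated. Let $D_*$ be the set of endpoints of their roots.

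Each $G$ of the phase now arises from $H$ by modifications with disjoint ports. There is one insertion for each isolated vertex of $W$. There is also one modification $\Delta_*$ of bounded size, with ports $D_*$, consisting of the non-isolated vertices of $W$.

### Step 2. The matrix $R$ is almost block diagonal on the ports

Put $\eta=n^{-1/2}$, and compare the eigenvalues of $R$ with those of $(\rho+\mathrm i\eta-sA)^{-1}$. They differ by at most $1/\eta$ on $\mathcal T$, by $O(1)$ on the constants, and by $C\min(1/\mu,\eta/\mu^2)$ elsewhere.

By (G2), summing over dyadic ranges of $\mu$, these differences total $O(n\sqrt\eta)$. By (G3), corresponding entries differ by $O(n^{a-1/4})$. Now apply (G4), (G1) and (3), with $\omega=\theta+O(\sqrt\eta)$. This gives
$$R(x,y)=g\sum_{\ell\le L}(s\theta)^\ell A_\ell(x,y)+O(n^{-b}).\tag{6}$$
Thus the block of an isolated vertex is $K_\theta+O(n^{-b})$. Entries between different port sets are $O(n^{-b})$.

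The same dyadic summation gives $R^2(x,x)\le Cn^a\kappa_1^{-1/2}$. By Cauchy–Schwarz,
$$\frac1n\sum_y|R(x,y)|\le Cn^{-1/3-10.5a}.$$

Fix $x$. For each $v\in J$, sum $\min(|R(x,y)|,n^{-b})$ over the endpoints $y$ of the roots of $v$. These variables lie in $[0,dn^{-b}]$. By (∗), their conditional means total $O(n^{-5.5a})$. An exponential moment with parameter $n^b/d$ shows that their total exceeds $n^{-5a}$ with probability $\exp(-\Omega(n^{b-5a}))$. Exclude this event for every $x$.

The off-block part of $R$ on the ports then has absolute row sums $O(n^{-5a})$, and hence norm $O(n^{-5a})$. With $\sigma=Cn^{-5a}$,
$$R|_D\preceq\bigoplus_{v\in W\text{ isolated}}(K_\theta+\sigma I)\ \oplus\ K_*,\qquad K_*=R|_{D_*}+\sigma I.\tag{7}$$

### Step 3. The non-isolated vertices are harmless

Let $\ell=\lfloor\frac12\log_d\log n\rfloor$. Let $B$ be the subgraph of $H$ induced within distance $\ell$ of $D_*$. Let $B'$ be $B$ with the non-isolated vertices of $W$ inserted, and let $B''$ be $B$ with all non-isolated vertices of $J$ inserted.

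These graphs have $O(\sqrt{\log n})$ vertices, and $B''\subset H^{j+3}$. By (G1), every component of $B$ and of $B''$ has at most one cycle. The same is true of $B'$. Indeed, $B''$ arises from $B'$ by insertions, and insertions preserve the existence of a connected subgraph with more edges than vertices.

Let $X,X'$ be the tree extensions of $B,B'$. Lemma 4 applies to both. Put
$$\Gamma=(\rho+1/n-sA_X)^{-1},\qquad K_\infty=\Gamma|_{D_*}.$$
The eigenvalues of $K_\infty$ lie between positive constants. Walks of length at most $\ell$ from $D_*$ agree in $H$ and $X$. So (3) and (6) give $K_*=K_\infty+o(1)$.

Given $w\in\mathbb R^{D_*}$, the function $f=\Gamma K_\infty^{-1}w$ restricts to $w$ on $D_*$ and satisfies $\langle f,\Gamma^{-1}f\rangle=w^\top K_\infty^{-1}w$. Hence
$$w^\top K_\infty^{-1}w+\Delta_*(w,t)\ge\langle(f,t),(\rho-sA_{X'})(f,t)\rangle-\kappa\|t\|^2\ge c(\|w\|^2+\|t\|^2).$$
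The last inequality applies Lemma 4 at boundedly many vertices.

The same bound, with $c/2$, holds for $K_*$. The form $\Delta_*$ has bounded coefficients, so its infimum in (1) is at least $-C\|\psi|_{D_*}\|^2$. By (5), this is $-o(\kappa)\|\psi\|^2$.

Extend $\hat\psi$, $u_\psi$ and $\tau_\psi$ by zero to edges outside $H$. Then $T_v=T_{\mathbf e_v}$ and $U_v=U_{\mathbf e_v}$ are defined for all $v\in J$. They are quadratic forms on $\mathcal T$ of norm $O(n^{-1+67a})$. Including the boundedly many non-isolated terms costs $o(\kappa)$. Since $|z-\rho|\le\sigma$, Lemma 3 and (7) give
$$Q_G(\psi+h,t)\ge Q_H(\psi)+\sum_{v\in J}\chi_v\big(T_v(\psi)-C_0\sigma U_v(\psi)\big)-o(\kappa)\|\psi\|^2,\tag{8}$$
where $\chi_v$ indicates that $v\in W$.

### Step 4. The early vertices push the spectrum inward

Fix one of the $O(m)$ pairs $(p,p')$ in (4). Then $\chi_v$ is determined by the chain and the coins up to time $v$.

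Apply Azuma's inequality to each matrix entry in an orthonormal basis of $\mathcal T$. Except with probability $n^{-\omega(1)}$, the sums $\sum\chi_vT_v$ and $\sum U_v$ differ in norm from the sums of their conditional means by at most
$$C\dim\mathcal T\cdot n^{-1+67a}\sqrt m\,\log n\le n^{-5/6+136a}=o(\kappa).$$
Exclude the exceptional events for all $(p,p')$. By (∗), we may compute the conditional means using independent uniform edges. The total error is $O(m\cdot(m/n)\cdot n^{-1+67a})=o(\kappa)$.

For uniform edges of $H$ we have $\mathbb EU_{\mathbf e}(\psi)=(d/n)\|\psi\|^2$. So the $U_v$ terms in (8) have total norm $O(\sigma m/n)+o(\kappa)=o(\kappa)$.

By (2), $\mathbb ET_{\mathbf e}$ has norm $O(\kappa_1/n)$ on $\mathcal T$, and $m\kappa_1/n=o(\kappa)$. This disposes of the vertices $v\le p$. It also disposes of the constant term $\frac12$ in the probability of being early. Vertices $v>p$ in $B_0$ contribute nothing.

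For $v\in B_i\cap(p,p']$ with $i\ge1$, it remains to evaluate $-\frac12\mathbb E[k(e_1,e_2)T_{\mathbf e}(\psi)]$. Here $k=k_{H^{i-1}}$, and the edges are uniform in $H^{i-1}$. Since $k$ has zero row sums, only the term of $T_{\mathbf e}$ involving both $e_1$ and $e_2$ survives. The value is
$$\alpha\,\mathbb E\big[k(e_1,e_2)\hat\psi(e_1)\hat\psi(e_2)\big]\ge0,\tag{9}$$
because $k$ is positive semidefinite. This holds whichever anchor defines $k$.

The whole block $B_{j+1}$, which has at least $m$ vertices, lies in $(p,p']$ and uses the kernel of $H$ itself. Since $\sum_e\hat\psi(e)\mathbf 1_e=(d+A)\psi$, for these vertices (9) equals
$$\alpha\lfloor n^{1-3a}\rfloor(rn)^{-2}\,\langle(d+A)\psi,F_H(d+A)\psi\rangle.$$

Let $\Pi$ project onto the eigenvectors in $\mathcal T$ with $\mu\le\kappa$. Their eigenvalues satisfy $\rho-2\kappa\le|\lambda|\le\rho+\kappa$. On them, both $F_H$ and $d+A$ are bounded below by positive constants. So the last display is at least $cn^{-1-3a}\|\Pi\psi\|^2$. Summing over $B_{j+1}$ gives at least $cn^a\kappa\|\Pi\psi\|^2$.

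Finally, $\mu\ge-2\kappa$ on $\mathcal T$, so $Q_H(\psi)\ge\kappa\|\psi\|^2-3\kappa\|\Pi\psi\|^2$. Substituting in (8),
$$Q_G(\psi+h,t)\ge(1-o(1))\kappa\|\psi\|^2+(cn^a-3)\kappa\|\Pi\psi\|^2\ge0.$$
This holds for both signs, which proves the Claim and Theorem 1. ∎

## 5. Proof of Theorem 2

Above $\rho$, identity (2) shows that even unbiased insertions push eigenvalues inward. We derandomize this effect in rounds, using large girth in place of (G3) and (G4).

**Constants.** Choose a rational $\theta<q^{-1/2}$ such that $z=\theta^{-1}+q\theta$ satisfies $\rho<z<\min(d,\rho+\varepsilon/2)$. Fix $\rho<\lambda_1<\lambda_2<z$.

Since $\rho_\theta<\rho$, there is $c_0>0$ such that, for both signs, (2) is at least $4c_0\|\psi\|^2$ on the span of the eigenvectors with $s\lambda\ge\rho$. Fix $\sigma>0$ small enough for Lemma 3 and with $C_0\sigma d\le c_0$. Put $Y_{\mathbf e}=T_{\mathbf e}-C_0\sigma U_{\mathbf e}$.

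Choose a polynomial $P$ with
$$0\le P(x)-\frac1{z-\min(x,\lambda_2)}\le\sigma\qquad(|x|\le d),$$
and let $\Lambda$ be its degree. Finally, take $\delta>0$ sufficiently small in terms of all these constants.

**A round.** A round starts from an $n$-vertex graph $H$ with $\lambda(H)\le z$, girth at least $\frac12(\log n)^{1/3}$, and a nonempty set of marked edges. It makes $m=\lfloor\delta n\rfloor$ insertions. We show how to ensure that:

- (i) every graph in the round has $\lambda\le\rho+\varepsilon$, and the last has $\lambda\le z$;
- (ii) at least a $\delta/5$ fraction of the marked edges is used;
- (iii) the edges of each insertion are pairwise at distance more than $\ell_n=\frac12\log_dn$ in the current graph.

For each sign, let $\mathcal T$ be spanned by the nontrivial eigenvectors with $s\lambda>\lambda_*$. Here $\lambda_*\in[\lambda_1,\lambda_2]$ is chosen at distance $\Omega(1/n)$ from the spectra of $\pm A$.

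If $2\ell$ is less than the girth, the projector onto $\mathcal T$ has diagonal entries at most $A^{2\ell}(x,x)/\lambda_1^{2\ell}\le(\rho/\lambda_1)^{2\ell}$. Hence
$$\psi(x)^2\le\zeta\|\psi\|^2\quad(\psi\in\mathcal T),\qquad\zeta=\exp(-\Omega((\log n)^{1/3})).\tag{10}$$

An edge of $H$ is *blocked* once it is within $H$-distance $\Lambda$ of an edge used in this round. Otherwise it is *available*. For small $\delta$, at least half the edges are always available. A tuple of available edges is *admissible* if its edges are pairwise at distance more than $\ell_n$, both in $H$ and in the current graph. We use only admissible tuples, so (iii) holds.

We have $R\preceq P(sA)$. On the ports, $P(sA)$ is block diagonal with one block for each used edge. Each block equals the corresponding block on the infinite tree. By the choice of $P$ and (3), $R|_D\preceq\bigoplus(K_\theta+\sigma I)$. Lemma 3 gives
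$$Q_G(\psi+h,t)\ge Q_H(\psi)+\sum Y_{\mathbf e}(\psi)\ge\sum Y_{\mathbf e}(\psi),\tag{11}$$
where the sums run over the insertions made so far.

**A random admissible tuple.** Let $M_{\mathbf e}(\psi)$ be the sum of $\psi(x)^2$ over the vertices within $H$-distance $\Lambda+1$ of $\mathbf e$. There is $C_1=C_1(d,\Lambda)$ such that a uniform admissible tuple satisfies $\mathbb EM_{\mathbf e}\preceq(C_1/n)I$ and blocks any given available edge with probability at most $C_1/n$.

Put $\xi=c_0\delta/2$. Suppose that, so far,
$$\sum M_{\mathbf e}\preceq(2C_1\delta+\xi)I\quad\text{on }\mathcal T.\tag{12}$$
Then for unit $\psi\in\mathcal T$, the sum of $u_\psi$ over the blocked edges is $O(\delta)$.

First take $r$ independent uniform available edges. By (2), the single-edge terms of $Y_{\mathbf e}(\psi)$ have total mean at least $(3c_0-O(\delta))/n$. The sum of $\hat\psi$ over available edges is minus its sum over blocked edges, so its square is $O(\delta n)$ by Cauchy–Schwarz. The cross terms therefore have mean $O(\delta/n)$.

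Given any one coordinate, the tuple is inadmissible with probability $O(n^{-1/2})$. Since $|Y_{\mathbf e}(\psi)|\le CU_{\mathbf e}(\psi)$, conditioning on admissibility changes the mean by $o(1/n)$. For small $\delta$ we conclude that $\mathbb EY_{\mathbf e}\succeq(2c_0/n)I$.

View $Y_{\mathbf e}$ and $M_{\mathbf e}$ as matrices on $\mathcal T$. By (10), both have norm $O(\zeta)$ and square at most $C\zeta M_{\mathbf e}$. Put $\beta=\log^2n$, so that $\beta\zeta=o(1)$. The inequality $e^x\le1+x+x^2$ for $|x|\le1$ gives
$$\mathbb Ee^{-\beta Y_{\mathbf e}}\preceq e^{-\beta c_0/n}I,\qquad\mathbb Ee^{\beta M_{\mathbf e}}\preceq e^{2\beta C_1/n}I.\tag{13}$$

**The potential.** After $i$ insertions, give each edge marked at the start of the round a value:

- $0$ if it has been used;
- $1$ if it is blocked and unused;
- $1-(m-i)/(4n)$ if it is available.

Let $\Psi_i$ be the average value. An available edge is used with probability at least $(1-o(1))/n$. The expected change in its value is therefore at most
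$$\frac1{4n}+\frac{C_1\delta}{4n}-\frac{3-o(1)}{4n}<0.$$

Define
$$\Phi_i=\Psi_i+\sum_{s=\pm1}\Big[\operatorname{tr}e^{\beta\left((ic_0/n-\xi)I-\sum Y_{\mathbf e}\right)}+\operatorname{tr}e^{\beta\left(\sum M_{\mathbf e}-(2iC_1/n+\xi)I\right)}\Big].$$
Initially $\Phi_0=1-\delta/4+o(1)$. Whenever $\Phi_i<1$, all the exponents are negative definite, so (12) holds. Then (13) and the Golden–Thompson inequality give $\mathbb E\Phi_{i+1}\le\Phi_i$.

Enumerate the $O(n^r)$ admissible tuples and choose one minimizing $\Phi_{i+1}$ to within $n^{-3}$. This takes polynomial time, since the gap at $\lambda_*$ lets us compute the projectors to the required precision. It keeps $\Phi_i\le1-\delta/5$ throughout the round.

Consequently $\sum Y_{\mathbf e}\succeq(ic_0/n-\xi)I$ at every step. By (11), $\lambda\le z+\xi\le\rho+\varepsilon$ throughout, and $\lambda\le z$ when $i=m$. This is (i). Since $\Psi_m$ is the fraction of marked edges left unused, (ii) holds as well.

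**Maintaining the girth.** Group the rounds into epochs. At the start of an epoch, mark all edges. The epoch ends after the first round that leaves no marked edge.

Suppose an epoch starts with $N$ vertices and girth at least $(\log N)^{1/3}$. By (ii), it has at most $(5/\delta)\log(rN)+1$ rounds. The order therefore stays below $N^7$.

By (iii), every cycle during the epoch either has length more than $\ell_N$ or is a subdivision of a cycle present at its start. So the girth stays at least $(\log N)^{1/3}\ge\frac12(\log n)^{1/3}$, as each round requires.

At the end of the epoch every original edge has been subdivided. The girth is then at least $2(\log N)^{1/3}\ge(\log N^7)^{1/3}$, so the next epoch can begin.

To start, we need one sufficiently large graph with $\lambda\le z$ and girth at least $(\log N)^{1/3}$. Paredes [Pa] constructs, for every $d\ge3$ and $z>\rho$, arbitrarily large $d$-regular graphs with $\lambda\le z$ and girth $\Omega(\sqrt{\log N})$. This proves Theorem 2. ∎

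## References

- [Al] N. Alon. Explicit expanders of every degree and size. *Combinatorica* 41 (2021).
- [CC] G. Cohen, I. Cohen. Spectral expanding expanders. CCC 2023.
- [CM] G. Cohen, G. Maor. Quantitative results on super-Ramanujan graphs. ECCC TR26-163 (2026).
- [DSV] M. Dinitz, M. Schapira, A. Valadarsky. Explicit expanding expanders. *Algorithmica* (2017); arXiv:1507.01196.
- [HMY] J. Huang, T. McKenzie, H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
- [HY] J. Huang, H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. arXiv:2102.00963.
- [LS] C. Law, K.-Y. Siu. Distributed construction of random expander networks. INFOCOM 2003.
- [ML] C. Masson, H. K. Lee. FlipHash: a constant-time consistent range-hashing algorithm. arXiv:2402.17549.
- [MOP] S. Mohanty, R. O'Donnell, P. Paredes. Explicit near-Ramanujan graphs of every degree. STOC 2020.
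- [Pa] P. Paredes. Spectrum preserving short cycle removal on regular graphs. STACS 2021.
- [SHPG] A. Singla, C.-Y. Hong, L. Popa, P. B. Godfrey. Jellyfish: networking data centers randomly. NSDI 2012.
- [Wo] N. Wormald. Models of random regular graphs. *Surveys in Combinatorics* (1999).
- [WX] A. Wigderson, D. Xiao. Derandomizing the Ahlswede–Winter matrix-valued Chernoff bound using pessimistic estimators, and applications. *Theory of Computing* 4 (2008).
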